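\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\uX}{\underline{X}}
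\newcommand{\tG}{\widetilde{G}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}

\title[Hodge structures without semisimplicity or finiteness]{Hodge structures on conformal blocks without semisimplicity or finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Godfard proved that the conformal blocks of a braided fusion category carry Hodge structures compatible with gluing. We remove the hypotheses of semisimplicity and finiteness. A rigid braided category with finite-dimensional morphism spaces carries a Tate-periodic mixed Hodge structure if and only if the eigenvalues of its double braidings have modulus $1$. Exactly one such structure is compatible with duality, and it is pure when the conformal blocks are semisimple. For a non-semisimple modular category it extends uniquely to all genera. An example shows that periodicity cannot be dropped. The proof replaces Ocneanu rigidity by a reflection symmetry.
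\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to determine which rigid braided categories have conformal blocks that carry Hodge structures. Godfard \cite{Go2} showed that all braided fusion categories do. His proof depends on Ocneanu rigidity, a property of semisimple categories with finitely many simple objects. We show that the existence of duals suffices, subject to one necessary condition on eigenvalues. This covers every finite braided tensor category, the non-semisimple modular functors of Lyubashenko, and categories with infinitely many simple objects.

\subsection{Conformal blocks}

In this article a \emph{braided category} is an essentially small $\C$-linear braided monoidal category with finite-dimensional morphism spaces. It need not be abelian. It is \emph{rigid} if every object has a dual.

The pure braid group acts on $\Hom(Y,X_1\otimes\dots\otimes X_n)$. This defines a local system $\cV(Y;X_1,\dots,X_n)$ on the space $\Conf_n$ of $n$ distinct points of $\C$ modulo translation, called a \emph{conformal block}. Composition of morphisms gives \emph{gluing maps}, which describe the blocks when points collide. If the category is finite, ribbon and non-degenerate, we call it \emph{modular}, whether or not it is semisimple. It then has conformal blocks $\cV_g(X_1,\dots,X_n)$ in every genus \cite{Ly1,Ly2}.

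\subsection{Hodge structures}

We write CVHS for polarizable complex variation of Hodge structures, and we allow rational bidegrees as in \cite{Go2}. The main theorem of \cite{Go2} says that the blocks of a braided or modular fusion category support CVHS compatible with gluing, and that these are unique up to shifts. For categories coming from Lie algebras, Hodge structures in genus $0$ also arise from hypergeometric integrals \cite{SV,BFM,Go1}.

The blocks of a general braided category are not semisimple, so mixed Hodge structures are needed. The appropriate ones are periodic under Tate twists. Let
\[
A=\bigoplus_{a\in\Q}\C\,\hbar^a
\]
be the algebra in Hodge structures in which $\hbar^a$ has bidegree $(a,a)$.

\begin{definition}\label{defperiodic}
A \emph{periodic variation} on a local system $E$ is an inductive limit $\cE$ of admissible variations of mixed Hodge structures, with a compatible structure of free $A$-module of finite rank, and an isomorphism from its specialization at $\hbar^a=1$ to $E$.
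\end{definition}

An admissible variation gives a periodic one by tensoring with $A$. Another example is the connection $d-\hbar\sum t_{ij}\,d\log(z_i-z_j)$, for arbitrary commuting nilpotent matrices $t_{ij}$.

A \emph{periodic Hodge structure} on a braided category is a family of periodic variations on its blocks for which the gluing, vacuum and permutation maps are morphisms. It is \emph{self-dual} if it is compatible with coevaluations and with transposition (Definitions \ref{defstructure} and \ref{defselfdual}).

\subsection{Existence and uniqueness}

\begin{theorem*}[Existence and uniqueness, (\ref{main})]
For a rigid braided category $\Cat$, the following are equivalent:
\begin{enumerate}
\item the eigenvalues of all double braidings $c_{Y,X}c_{X,Y}$ have modulus $1$;
\item every composition factor of every conformal block supports a CVHS;
\item $\Cat$ admits a periodic Hodge structure.
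\end{enumerate}
In that case $\Cat$ has exactly one self-dual periodic Hodge structure, and linear braided functors between such categories preserve it. If all the blocks are semisimple, it comes from a family of CVHS of weight $0$ with bidegrees in $\frac12\Z$, compatible with gluing.
\end{theorem*}

Condition (1) holds in every finite braided tensor category, by Etingof's form of Vafa's theorem \cite{Et}. In particular the theorem applies to every finite-dimensional quasitriangular Hopf algebra.

\begin{theorem*}[All genera, (\ref{mainmodular})]
Let $\Cat$ be a modular category, not necessarily semisimple. Its self-dual periodic Hodge structure extends uniquely to the blocks $\cV_g(X_1,\dots,X_n)$ of all genera, compatibly with gluing. In particular, every composition factor of these local systems supports a CVHS.
\end{theorem*}

The blocks of fusion categories are semisimple \cite{Go3}. For these categories we therefore recover the existence theorem of \cite{Go2}, with a canonical and functorial choice of shift, and with bidegrees in $\frac12\Z$ instead of $\Q$.

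One might hope for ordinary mixed Hodge structures in place of periodic ones. This is false.

\begin{proposition*}[(\ref{counterexample})]
There is a finite braided tensor category with a conformal block that underlies no admissible variation of mixed Hodge structures.
\end{proposition*}

\begin{remark}
We do not decide whether periodicity can be dropped for a finite category when all labels are projective. As in the main theorem of \cite{Go2}, polarizations exist on each block (here on its graded pieces), and we do not claim that they are compatible with gluing.
\end{remark}

\subsection{Outline of the proof}

As in \cite{Go2}, we deform all the blocks at once by multiplying their Higgs fields by a scalar, here some $\lambda\in U(1)$. Mixed twistor theory allows us to do so for local systems that are not semisimple. The result is a new braided category $\Cat_\lambda$, which we must compare with $\Cat$.

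Taking duals in a rigid category reflects braids. This reflection is antiholomorphic on $\Conf_n$, so it exchanges $\lambda$ and $\lambda^{-1}$. For $\lambda$ close to $1$, any given objects still have duals in $\Cat_\lambda$. Comparing the dualities of $\Cat$ and of $\Cat_\lambda$ then identifies $\Cat_\lambda$ with $\Cat_{\lambda^{-1}}$ on these objects. Hence the composition factors of the blocks are fixed by the circle, and they support CVHS.

Once this is known, the Tannakian group $G$ of mixed Hodge structures acts on braided structures, and we repeat the argument for $G$. The part of $\Lie G$ on which the reflection acts by $-1$ generates a subgroup $G'$, which misses only the weight torus. Periodic variations are the $G'$-equivariant local systems, and this gives existence. Uniqueness follows from an explicit formula \eqref{formula} in terms of four-point blocks. In higher genus, we express Dehn twists by pushing a point along a curve. This adapts the use of curve operators in \cite{AU} and \cite[\S5]{Go2}.

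The action of automorphisms of completed braid groups on braided categories is due to Drinfeld \cite{Dr}. For the behavior of duals under this action in the prounipotent case, see for instance \cite{RS}. Our invariance under $G'$ is parallel to the independence of the choice of associator proved in \cite{Dr,LM,EG}. The Tannakian arguments of Section \ref{sectiontools} are of a standard kind; compare \cite{DE}.

\subsection{Organization of the paper}

Section \ref{sectiontools} states the results of Hodge theory that we use and constructs the deformations. Section \ref{sectionhodge} contains the definitions, the main statement and the counterexample. The reflection argument is in Section \ref{sectionreflection}, and Section \ref{sectionproof} completes the proof for braided categories. Section \ref{sectionmodular} treats modular functors.

\section{Mixed twistor and Hodge structures}\label{sectiontools}

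\subsection{Admissible variations}

Let $B$ be a connected smooth quasi-projective complex variety, or the quotient stack of one by a finite group. Suppose that $B$ is the complement of a normal crossing divisor, and let $Z$ be a stratum of that divisor. A local system on $B$ specializes to a local system on the normal bundle of $Z$ minus its coordinate hyperplanes, which we denote $N_Z^\circ$.

A \emph{tangential map} $f$ from $B'$ to $B$ is an algebraic map from $B'$ to $B$ or to some $N_Z^\circ$. The functor $f^*$ is specialization followed by pullback. In practice such a map is given by a formula involving small parameters, of which one keeps the leading coefficients, and one composes by substitution. A \emph{base point} is a tangential map from a point. See \cite[\S15]{De1} and \cite{DPP}.

Let $\cT(B)$ be the category of admissible graded-polarizable variations of mixed twistor structures \cite{Si2,Mo2} whose graded pieces come from tame harmonic bundles with nilpotent Higgs residues. Each $\lambda\in U(1)$ gives a realization $\omega_\lambda$ in local systems. On a harmonic bundle with flat connection $D+\theta+\theta^\dagger$, where $D$ is unitary, it is given by the connection
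\begin{equation}\label{twistorline}
D+\lambda^{-1}\theta+\lambda\theta^\dagger .
\end{equation}
We put $\omega=\omega_1$.

Let $\cH(B)$ be the category of admissible graded-polarizable complex variations of mixed Hodge structures $(W,F,\overline F)$. By the Rees construction these are the objects of $\cT(B)$ made equivariant under rescaling of $\lambda$, and all their realizations are identified with $\omega$. For quasi-unipotent monodromy this is the usual notion \cite{Ka}. We adjoin to $\cH(B)$ the direct sums of shifts of its objects by rational bidegrees.

Let $\cL^t(B)$ be the category of local systems whose local monodromies at infinity have eigenvalues of modulus $1$. Let $\cL(B)\subset\cL^t(B)$ consist of those whose composition factors support CVHS. We use the following known results.

\begin{theorem}[\cite{Mo1,Mo2}]\label{input}
Let $\mathcal S$ be $\cT$ or $\cH$.
\begin{enumerate}
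\item[(a)] The category $\mathcal S(B)$ is a rigid abelian tensor category, and the realizations are exact faithful tensor functors. Pullback along algebraic maps preserves $\mathcal S$.
\item[(b)] Specialization lifts to an exact tensor functor $\mathcal S(B)\to\mathcal S(N_Z^\circ)$. It is transitive, and commutes with pullback along maps of normal crossing pairs. Parallel transport in $\omega_\lambda\cE$ between two base points is continuous in $\lambda$.
\item[(c)] Every $\cE\in\mathcal S(B)$ has a constant subobject with realization $H^0(B,\omega\cE)$. There is an extension of a constant object $H$ by $\cE$ whose connecting map $\omega H\to H^1(B,\omega\cE)$ is onto.
\item[(d)] The realizations of the pure objects of $\cT(B)$ are the semisimple objects of $\cL^t(B)$. On a simple one, the corresponding harmonic metric is unique up to a scalar. The pure objects of $\cH(B)$ are the CVHS.
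\end{enumerate}
\end{theorem}

For (a) and (b), see \cite[Chapters 8 and 9]{Mo2}. The specialization restricts the canonical extension to $Z$, and replaces $W$ by the relative monodromy filtration of any positive combination of the logarithms of the unipotent local monodromies. Part (c) comes from the direct image to a point \cite[Chapter 14]{Mo2}: one takes the relative cohomology $H=H^1(B,x;\cE)$ and the universal extension split at $x$. Part (d) is in \cite[Part 5]{Mo1}. These constructions are canonical and commute with rescaling $\lambda$, so they apply to $\cH$. In the quasi-unipotent case, which is enough for finite categories, the statements on $\cH$ go back to \cite{Ka,Sa}. See also \cite[\S4]{BBT}.

By (b), an object of $\mathcal S(B)$ has a fiber in $\mathcal S(\pt)$ at every base point, and $(f^*\cE)_x=\cE_{f(x)}$ for a tangential map $f$.

For a simple $E\in\cL^t(B)$, let $\lambda\cdot E$ be the local system \eqref{twistorline}. By (d), this is an action of $U(1)$ on isomorphism classes. It commutes with duals. The second assertion below is Simpson's \cite[\S4]{Si1}.

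\begin{lemma}\label{circle}
If $\tau$ is an antiholomorphic involution of $B$ given by a real structure, then $\tau^*(\lambda\cdot E)=\lambda^{-1}\cdot\tau^*E$. If some $\lambda$ of infinite order preserves a finite set of simple local systems, then each of them supports a CVHS.
\end{lemma}

\begin{proof}
The Higgs field of $\tau^*E$ is $\tau^*\theta^\dagger$, which gives the first assertion. For the second, replace $\lambda$ by a power that fixes $E$. By uniqueness of the metric, there is a $D$-parallel isometry $\phi$ with $\phi\theta=\lambda^{-1}\theta\phi$. The eigenbundles of $\phi$ form a Hodge decomposition.
\end{proof}

In particular $\omega$ sends $\cH(B)$ into $\cL(B)$.

\subsection{Twisting local systems}

For base points $x,y$, let $\Pi(B;x,y)$ be the affine scheme of tensor isomorphisms between the fiber functors of $\cL(B)$ at $x$ and $y$. Define $\Pi^t$ in the same way from $\cL^t(B)$. Paths are Zariski dense in these schemes, and tangential maps induce morphisms between them. From now on $R$ is a commutative $\C$-algebra.

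\begin{lemma}\label{transport}
Let $u:\omega_x\otimes R\to\omega_y\otimes R$ be a tensor isomorphism on $\cH(B)$ that commutes with all morphisms of local systems $\omega\cE\to\omega\cF$. Then $u$ comes from a unique $R$-point of $\Pi(B;x,y)$. The same holds for $\cT$ and $\Pi^t$.
\end{lemma}

\begin{proof}
We first show, by induction on the length, that every $E\in\cL(B)$ embeds in some $\omega\cE$. Write $E$ as an extension of a simple object $\omega\cF$ by $E'\subset\omega\cE'$. Then $E$ embeds in the pushout, which is an extension of $\omega\cF$ by $\omega\cE'$. Theorem \ref{input}(c) for $\cF^\vee\otimes\cE'$ gives an extension $\mathcal U$ of $\cF\otimes H$ by $\cE'$. The pushout is the pullback of $\omega\mathcal U$ along a vector of $\omega H$, so it embeds in $\omega(\mathcal U\oplus\cF)$.

Applying this to quotients, every local subsystem of an $\omega\cE$ is the kernel of a morphism to some $\omega\cF$. It is therefore preserved by $u$. This defines $u$ on each object of $\cL(B)$. Since $u$ also preserves graphs of morphisms, the definition is independent of the embedding and natural. It is clearly compatible with tensor products. The twistor case is identical.
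\end{proof}

Let $G$ be the Tannakian group of $\cH(\pt)$ for the functor $\omega$. It acts on every fiber of every object of $\cH(B)$. Let $h\in G(R)$ and $u\in\Pi(B;x,y)(R)$. Let $\gamma:\omega_1\to\omega_\lambda$ be a tensor isomorphism on $\cT(\pt)$, and $\beta$ a path from $x$ to $y$. We set
\[
h\cdot u=h_y\,u\,h_x^{-1},\qquad \beta^\gamma=\gamma_y^{-1}\,\omega_\lambda(\beta)\,\gamma_x .
\]

\begin{proposition}\label{twists}
The first formula defines an action of $G$ on $\Pi(B;x,y)$, and the second defines a $\C$-point of $\Pi^t(B;x,y)$. Both operations commute with composition of paths and with tangential maps. There is a family $\gamma_\lambda:\omega_1\to\omega_\lambda$, continuous in $\lambda$, with $\gamma_1=\id$.
\end{proposition}

\begin{proof}
By Theorem \ref{input}(c), the morphisms $\omega\cE\to\omega\cF$ form the realization of a constant subobject of $\cE^\vee\otimes\cF$. Conjugating such a morphism fiberwise by $h^{-1}$ or by $\gamma$ therefore gives a flat morphism again. So Lemma \ref{transport} applies. Compatibility with tangential maps follows from $(f^*\cE)_x=\cE_{f(x)}$.

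A mixed twistor structure is a filtered vector bundle on $\mathbb P^1$, and $\omega_\lambda$ is its fiber at $\lambda$. The isomorphisms $\omega_1\to\omega_\lambda$ thus form a torsor over $\mathrm{Spec}\,\C[\lambda^{\pm1}]$ under the Tannakian group of $\cT(\pt)$. This group is an extension of $\Gm$ by a countable limit of unipotent groups. The base is affine with trivial Picard group, so the torsor has a section. We normalize it at $\lambda=1$.
\end{proof}

We write $E^h$ for the local system of $R$-modules with fibers $E_x\otimes R$, in which a path $\beta$ acts as $h\cdot\beta$. We define $E^\gamma$ similarly, and call both \emph{twists} of $E$. A morphism of local systems is also a morphism of their twists, and twisting commutes with tensor products and tangential pullbacks. For simple $E$ we have $E^\gamma\simeq\lambda\cdot E$.

\subsection{The Hodge group and periodic variations}

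By Deligne \cite{De2}, a mixed Hodge structure amounts to a bigraded vector space with an automorphism $\exp(\sum_{p,q\geq1}z_{p,q})$, where $z_{p,q}$ is an arbitrary operator of integral bidegree $(-p,-q)$. This automorphism compares the two splittings of $W$ attached to $F$ and $\overline F$. We identify the underlying space with $\mathrm{Gr}^W$ by the midpoint of these splittings. Then
\[
G=U\rtimes(\bT_w\times\bT),
\]
where $U$ is the free prounipotent group on the $z_{p,q}$. The protori $\bT_w$ and $\bT$ have character group $\Q$, and act in bidegree $(p,q)$ by $t^{p+q}$ and $t^{p-q}$. We put
\[
G'=U\rtimes\bT .
\]

Exchanging $F$ and $\overline F$ defines an involution $\sigma$ of $G$. It transposes the bigrading and inverts Deligne's automorphism. So $\sigma$ fixes $\bT_w$, inverts $\bT$, and sends $z_{p,q}$ to $-z_{q,p}$. For $\tau$ as in Lemma \ref{circle}, pulling back by $\tau$ and exchanging $F$ and $\overline F$ preserves $\cH(B)$. Hence
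\begin{equation}\label{tausigma}
\tau(h\cdot u)=\sigma(h)\cdot\tau(u).
\end{equation}

\begin{lemma}\label{generate}
Let $\mathfrak g^-=\{\xi\in\Lie G\mid\sigma\xi=-\xi\}$. Then $\mathfrak g^-\subset\Lie G'$, and any closed subgroup of $G$ whose Lie algebra contains $\mathfrak g^-$ contains $G'$.
\end{lemma}

\begin{proof}
The involution $\sigma$ is trivial on $G/G'$. The space $\mathfrak g^-$ contains $\Lie\bT$ and the elements $z_{p,q}+z_{q,p}$. Bracketing these gives $(p-q)(z_{p,q}-z_{q,p})$. So $\mathfrak g^-$ topologically generates $\Lie G'$, and $G'$ is connected.
\end{proof}

For $K=G$ or $G'$, a \emph{$K$-structure} on $E\in\cL(B)$ is an algebraic action of $K$ on each fiber, such that $h\cdot u$ acts on $E$ as $h_yuh_x^{-1}$. Equivalently, it is an extension of the monodromy on one fiber to a representation of $\Pi(B;x,x)\rtimes K$. A flat map that is equivariant on one fiber is equivariant on all fibers.

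\begin{proposition}\label{dictionary}
Objects of $\cH(B)$ are the same as local systems in $\cL(B)$ with a $G$-structure. Periodic variations are the same as local systems in $\cL(B)$ with a $G'$-structure. Both equivalences respect tensor products and tangential pullbacks.
\end{proposition}

\begin{proof}
Let $P$ be the Tannakian group of $\cH(B)$ at $x$. Constant variations give a surjection $P\to G$, which is split by the fiber at $x$. Its kernel acts trivially on constant objects, so it commutes with all morphisms $\omega\cE\to\omega\cF$. By Lemma \ref{transport} this kernel is $\Pi(B;x,x)$. This proves the first assertion.

Let $P'=\Pi(B;x,x)\rtimes G'$. Then $P/P'=G/G'=\mathrm{Spec}\,A$. A periodic variation is a $P$-equivariant vector bundle on this homogeneous space; any such bundle is free, since $\bT_w$ acts simply transitively. Taking the fiber at $\hbar^a=1$ identifies these bundles with representations of $P'$. The compatibilities are checked fiber by fiber.
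\end{proof}

Call a base point of $\Gm^k$ \emph{unitary} if its coordinates, or their leading coefficients, have modulus $1$.

\begin{lemma}\label{torus}
If $x,y$ are unitary base points, then $G'$ acts trivially on $\Pi(\Gm^k;x,y)$.
\end{lemma}

\begin{proof}
The Tannakian category $\cL(\Gm^k)$ is generated by unitary local systems of rank one and by the Kummer variations of the coordinates $z_i$. The former have type $(0,0)$. The fiber of a Kummer variation is the extension of $\C(0)$ by $\C(1)$ with class $\log|z_i|$, so it splits at a unitary base point. Thus $G'$ acts trivially on all these fibers at $x$ and $y$.
\end{proof}

\section{Hodge structures on braided categories}\label{sectionhodge}

\subsection{Conformal blocks and their twists}

By a \emph{word} we mean a parenthesized ordering of $1,\dots,n$. A word $T$ defines a base point $z_T$ of $\Conf_n$. We set $z_T=0$ for a single letter, and
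\[
z_{(ST)}=\epsilon\,\bigl(z_S-\tfrac12,\ z_T+\tfrac12\bigr)
\]
with a new small parameter $\epsilon$. The tangential map $\circ_i$ from $\Conf_n\times\Conf_m$ to $\Conf_{n+m-1}$ replaces $z_i$ by the points $z_i+\epsilon w_j$. The maps $\circ_i$, the permutations and the forgetful maps send words to words. The paths between words form the operad of parenthesized braids, whose algebras are the braided monoidal categories \cite[Chapter 6]{Fr}.

Let $\Cat$ be a braided category and $\uX=(X_1,\dots,X_n)$ a list of objects. A word $T$ gives a tensor product $T(\uX)$, and a path $\beta:S\to T$ gives a morphism $\beta_{\uX}:S(\uX)\to T(\uX)$. The block $\cV(Y;\uX)$ has fiber $\Hom(Y,T(\uX))$ at $T$. Blocks come with permutation isomorphisms, vacuum isomorphisms that forget a point labelled $\one$, and gluing maps
\[
\cV(Y;\dots,Z,\dots)\boxtimes\cV(Z;\uX')\longrightarrow\circ_i^*\,\cV(Y;\dots,\uX',\dots).
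\]

Suppose that all blocks lie in $\cL$. By Yoneda's lemma, each $u\in\Pi(\Conf_n;S,T)(R)$ defines a morphism $u_{\uX}:S(\uX)\to T(\uX)$ in $\Cat\otimes R$. This assignment is natural in $\uX$. It is compatible with composition, permutations, units and braided functors, and with the maps $u\mapsto u\circ_i\id$ and $u\mapsto\id\circ_iu$. Indeed these are algebraic identities in $u$, and they hold for paths.

By Proposition \ref{twists}, for $h\in G(R)$ the morphisms $(h\cdot\beta)_{\uX}$ satisfy the same operadic relations as the $\beta_{\uX}$. They define an $R$-linear braided category $\Cat^h$, whose blocks are the twists of those of $\Cat$. It has the same objects, morphisms, tensor product and unit constraints as $\Cat\otimes R$. If the blocks lie in $\cL^t$, we define $\Cat^\gamma$ in the same way.

\subsection{Definition of Hodge structure}

\begin{definition}\label{defstructure}
A \emph{periodic Hodge structure} on $\Cat$ is a periodic variation on each block $\cV(Y;X_1,\dots,X_n)$, $n\geq1$, such that the gluing, vacuum and permutation maps are morphisms. For $n=1$ we require the trivial variation $\Hom(Y,X_1)\otimes A$.
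\end{definition}

Let $J_{X,Y}\in\Aut(X\otimes Y)$ be a natural family in $\Cat\otimes R$ with $J_{X,\one}=J_{\one,X}=\id$. It defines automorphisms $J_T$ of $T(\uX)$ by the rule $J_{(ST)}=J_{S(\uX),T(\uX)}\circ(J_S\otimes J_T)$. Assuming that the blocks lie in $\cL$, let $\tG(R)$ be the set of pairs $(h,J)$ with $h\in G(R)$ and
\begin{equation}\label{deftG}
(h\cdot u)_{\uX}=J_T\,u_{\uX}\,J_S^{-1}\qquad\text{for all }u:S\to T\text{ and all }\uX.
\end{equation}
It suffices to check this for paths. Then $\tG$ is a closed subgroup scheme of the affine group scheme $G\times\prod_{X,Y}\Aut(X\otimes Y)$.

\begin{lemma}\label{sections}
Periodic Hodge structures on $\Cat$ correspond to homomorphisms $G'\to\tG$ of the form $h\mapsto(h,\rho(h))$.
\end{lemma}

\begin{proof}
We use Proposition \ref{dictionary}. Given a structure, $G'$ acts on $\Hom(Y,X_1\otimes X_2)$ naturally in all three objects, by gluing with the blocks for $n=1$. It therefore acts through a natural family $\rho_{X_1,X_2}:G'\to\Aut(X_1\otimes X_2)$. The vacuum maps give $\rho_{X,\one}=\rho_{\one,X}=\id$. The gluing maps show that $G'$ acts on the fiber at $T$ by $\rho_T$, and \eqref{deftG} is then the definition of a $G'$-structure. Conversely, given $\rho$, the $\rho_T$ define $G'$-structures, and the structure maps are equivariant by naturality.
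\end{proof}

For $\Cat$ rigid, fix duals with $\coev_X:\one\to X\otimes X^*$ and $\ev_X:X^*\otimes X\to\one$. We identify $(X\otimes Y)^*$ with $Y^*\otimes X^*$ in the usual way.

\begin{definition}\label{defselfdual}
A periodic Hodge structure $\rho$ is \emph{self-dual} if for all $h\in G'(R)$,
\[
\rho_{X,X^*}(h)\circ\coev_X=\coev_X\qquad\text{and}\qquad\rho_{X,Y}(\sigma h)^*=\rho_{Y^*,X^*}(h)^{-1}.
\]
\end{definition}

\subsection{Existence and uniqueness}

\begin{theorem}\label{main}
For a rigid braided category $\Cat$, the following are equivalent:
\begin{enumerate}
\item the eigenvalues of every $c_{Y,X}c_{X,Y}\in\End(X\otimes Y)$ have modulus $1$;
\item every composition factor of every conformal block supports a CVHS;
\item $\Cat$ admits a periodic Hodge structure.
\end{enumerate}
In that case $\Cat$ has exactly one self-dual periodic Hodge structure. A linear braided functor between two such categories induces morphisms of periodic variations on blocks.

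If moreover all blocks are semisimple, the self-dual structure is obtained by tensoring with $A$ a family of CVHS of weight $0$ with bidegrees in $\frac12\Z$, for which the gluing, vacuum and permutation maps are morphisms.
\end{theorem}

\subsection{Periodicity is necessary}

Let $W$ be an odd symplectic vector space. Let $t=\sum(w\otimes w'-w'\otimes w)$, summed over the pairs $(w,w')$ of a symplectic basis. Finite-dimensional supermodules over $\bigwedge W$ form a finite tensor category. The super flip composed with $\exp(t/2)$ is a braiding on it. This is the untwisted sector of the modular category of symplectic fermions \cite{FGR}.

\begin{proposition}\label{counterexample}
For $\dim W=16$, this category has a block on $\Conf_4$ that underlies no admissible variation of mixed Hodge structures.
\end{proposition}

\begin{proof}
Denote the pairs by $(x_k,x_k')$ and $(y_k,y_k')$ for $k=1,2,3$, and by $(a,a')$ and $(b,b')$. Let $X_1,X_2,X_3,X_4$ be the exterior algebras on the $x_k$, the $y_k$, the $x'_k$ and the $y'_k$, with these generators acting by multiplication. Let $a,a',b,b'$ act on $X_1,X_2,X_3,X_4$ respectively as the product of the three generators. All other actions of basis vectors are zero.

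Let $Y=X_1\otimes\dots\otimes X_4$. The standard pure braids act on $\cV(Y;\uX)$ by the commuting operators $\exp(t_{ij})$. We have $t_{13}=\sum x_kx'_k$, $t_{24}=\sum y_ky'_k$, $t_{12}=aa'$ and $t_{34}=bb'$. Hence
\[
t_{13}^3\,t_{24}^3=\pm36\,t_{12}\,t_{34}\neq0 .
\]
The block is the pullback of a unipotent local system on $\Gm^6$, and $\bT_w$ acts on $H_1(\Gm^6)=\C(1)^6$ by a character $\chi$ of infinite order. A $G$-structure would give $ht_{ij}h^{-1}=\chi(h)t_{ij}$ for $h\in\bT_w$. The relation would then force $\chi^6=\chi^2$.
\end{proof}

\section{Duality and reflection}\label{sectionreflection}

\subsection{Duals in twisted categories}

Let $\tau$ be the involution of $\Conf_n$ induced by $z\mapsto-\overline z$. It sends a word $T$ to the reversed word $\tau T$. Suppose that $X_1,\dots,X_n$ have duals in some braided category. Nesting coevaluations gives isomorphisms $\delta_T:T(\uX)^*\to(\tau T)(\uX^*)$, and for every path $\beta:S\to T$,
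\begin{equation}\label{reflection}
\delta_S\circ(\beta_{\uX})^*\circ\delta_T^{-1}=\bigl((\tau\beta)_{\uX^*}\bigr)^{-1}.
\end{equation}
For the associator, this says that duality is a monoidal functor. For the braiding, it is the identity $(c_{X,Y})^*=c_{X^*,Y^*}$. These two paths generate the operad.

\begin{lemma}\label{duals}
Let $\Cat$ be rigid, and let $\Cat'$ be $\Cat^h$ or $\Cat^\gamma$. Let $s\in\End(X)$ and $s'\in\End(X^*)$ be the two zigzag composites of $\coev_X$ and $\ev_X$, computed with the associator of $\Cat'$. If they are invertible, then $X^*$ is a dual of $X$ in $\Cat'$, with the same coevaluation. Morphisms between such objects have the same transposes in $\Cat$ and in $\Cat'$.
\end{lemma}

\begin{proof}
Replace $\ev_X$ by $\ev_X\circ(\id\otimes s^{-1})$. The first zigzag becomes the identity, so the second becomes an idempotent. The second equals $(s^{-1})^*s'$, which is invertible, so it is the identity too. The transpose of $f:X\to Y$ is determined by $(f\otimes\id)\coev_X=(\id\otimes f^*)\coev_Y$, an equation that involves no associator.
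\end{proof}

\subsection{Composition factors}

\begin{proposition}\label{factors}
In Theorem \ref{main}, condition (1) implies condition (2).
\end{proposition}

\begin{proof}
The space $\Conf_n$ is a $\Gm$-bundle over $M_{0,n+1}$. Each of its local monodromies at infinity is therefore conjugate to a product of powers of a full twist on consecutive strands and of the central full twist. A full twist is a product of commuting double braidings. So (1) implies that the blocks lie in $\cL^t$, and the categories $\Cat^\gamma$ are defined.

Fix $\uX$. Let $\mathcal J(\uX)$ be the finite set of simple modules over the image of the group algebra of the pure braid group in $\End(X_1\otimes\dots\otimes X_n)$. These are exactly the composition factors of the blocks $\cV(Y;\uX)$, as $Y$ varies. By \eqref{reflection},
\[
\mathcal J(\uX^*)=\tau^*\mathcal J(\uX)^\vee .
\]

Take $\gamma=\gamma_\lambda$ from Proposition \ref{twists}, with $\lambda$ of infinite order and close to $1$. The zigzags of the $X_i$ in $\Cat^\gamma$ are close to the identity. By Lemma \ref{duals}, the $X_i^*$ are still their duals, so the last equality also holds for $\Cat^\gamma$. Twisting replaces each composition factor $E$ by $\lambda\cdot E$. Using Lemma \ref{circle}, we get
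\[
\lambda\cdot\mathcal J(\uX^*)=\tau^*\bigl(\lambda\cdot\mathcal J(\uX)\bigr)^\vee=\lambda^{-1}\cdot\mathcal J(\uX^*).
\]
So $\lambda^2$ preserves $\mathcal J(\uX^*)$, and hence $\mathcal J(\uX)$. Lemma \ref{circle} concludes.
\end{proof}

\subsection{Invariance under \texorpdfstring{$G'$}{G'}}

\begin{proposition}\label{invariance}
Let $\Cat$ be rigid, with blocks in $\cL$. Then the image of $\tG\to G$ contains $G'$.
\end{proposition}

\begin{proof}
Let $\xi\in\mathfrak g^-$, $R=\C[\varepsilon]/(\varepsilon^2)$ and $h=1+\varepsilon\xi\in G(R)$. All zigzags of $\Cat^h$ are congruent to the identity modulo $\varepsilon$. By Lemma \ref{duals}, $\Cat^h$ is rigid, with the same duality functor as $\Cat\otimes R$. Only the isomorphisms $\delta_T$ change. Denote the new ones by $\delta^h_T$.

Equation \eqref{reflection} for $\Cat^h$ reads
\[
\delta^h_S\,\bigl((h\cdot\beta)_{\uX}\bigr)^*\,(\delta^h_T)^{-1}=\bigl((h\cdot\tau\beta)_{\uX^*}\bigr)^{-1}.
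\]
For $\Cat$, equation \eqref{reflection} extends by density to all points of $\Pi$. Applying it to $\sigma(h)\cdot\beta$ and using \eqref{tausigma}, we obtain
\[
\delta_S\,\bigl((\sigma(h)\cdot\beta)_{\uX}\bigr)^*\,\delta_T^{-1}=\bigl((h\cdot\tau\beta)_{\uX^*}\bigr)^{-1}.
\]

Define $J_T$ by $(J_T)^*=\delta_T^{-1}\delta_T^h$. Both $\delta$ and $\delta^h$ are built recursively from natural isomorphisms for two letters, and they agree when one object is $\one$. So the $J_T$ come from a natural family $J_{X,Y}$ as in Section \ref{sectionhodge}. Comparing the two equations gives
\[
(h\cdot u)_{\uX}=J_T\,(\sigma(h)\cdot u)_{\uX}\,J_S^{-1},
\]
first for paths $u$ and then for all $u$. Replacing $u$ by $\sigma(h)^{-1}\cdot u$ shows that $(h\sigma(h)^{-1},J)\in\tG(R)$. Now $h\sigma(h)^{-1}=1+2\varepsilon\xi$. So the image of $\tG$ is a closed subgroup whose Lie algebra contains $\mathfrak g^-$, and Lemma \ref{generate} applies.
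\end{proof}

\section{Proof of existence and uniqueness for braided categories}\label{sectionproof}

We prove Theorem \ref{main}. Condition (3) implies (2) by Proposition \ref{dictionary}. A CVHS of rank one is unitary, so (2) for the blocks $\cV(X\otimes Y;X,Y)$ implies (1). By Proposition \ref{factors}, (1) implies (2). We assume (2) from now on.

\subsection{Existence}

\begin{lemma}\label{split}
Let $H\to G'$ be a surjection of affine group schemes over $\C$, and suppose that $\sigma$ lifts to an involution of $H$. Then there is a $\sigma$-equivariant homomorphic section.
\end{lemma}

\begin{proof}
Let $H_\bT$ be the preimage of $\bT$. By \cite{HM}, $H_\bT\rtimes\langle\sigma\rangle$ has a Levi subgroup containing $\sigma$. So $H_\bT$ has a $\sigma$-stable Levi subgroup. The connected center $Z$ of its identity component is a protorus that surjects onto $\bT$. The inclusion of $\Q$ in the character group of $Z$ has a retraction, because $\Q$ is divisible. Averaging makes the retraction $\sigma$-equivariant. This gives an equivariant section over $\bT$.

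The proreductive group $\bT\rtimes\langle\sigma\rangle$ now acts on the prounipotent radical $H_u$, which surjects onto $U$. By complete reducibility, $\Lie H_u\to\Lie U$ has a continuous equivariant linear section. Restrict it to the generators $z_{p,q}$. Since $U$ is free, this defines an equivariant homomorphism $U\to H_u$. The two sections combine to a section over $U\rtimes\bT$.
\end{proof}

Let $H\subset\tG$ be the preimage of $G'$. It surjects onto $G'$ by Proposition \ref{invariance}. If $(h,J)\in H(R)$, then $J$ commutes with the braiding, by \eqref{deftG} and Lemma \ref{torus} for $\Conf_2=\Gm$.

Define $J^\sigma$ by $(J^\sigma_{X,Y})^*=(J_{Y^*,X^*})^{-1}$. Transposing \eqref{deftG} by means of \eqref{reflection} and \eqref{tausigma} shows that $(\sigma h,J^\sigma)\in H(R)$. This is an endomorphism of $H$ lifting $\sigma$. Drinfeld's natural isomorphism $X\to X^{**}$ is monoidal up to the double braiding \cite[\S8.9]{EGNO}. So $J^{\sigma\sigma}$ is the conjugate of $J$ by the double braiding, which is $J$ itself.

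Lemmas \ref{split} and \ref{sections} now give a periodic Hodge structure $\rho$ with $\rho(\sigma h)=\rho(h)^\sigma$. This proves (3), and $\rho$ satisfies the second condition of Definition \ref{defselfdual}.

To obtain the first condition, define $\nu_X:G'\to\Aut(X)$ by
\[
\rho_{X,X^*}(h)\circ\coev_X=(\nu_X(h)\otimes\id)\circ\coev_X .
\]
By naturality, $\nu$ is a homomorphism to the commutative group of automorphisms of the identity functor, $\nu_\one=\id$, and $\rho_{X,Y}$ acts on $\Hom(\one,X\otimes Y)$ as $\nu_X\otimes\id$. Since $\rho$ commutes with the braiding, it also acts there as $\id\otimes\nu_Y$. Hence $\nu_{X^*}=\nu_X^*$.

The abelianization of $G'$ is the product of $\bT$ and of the additive groups generated by the $z_{p,p}$. On it, squaring is an automorphism and $\sigma$ is inversion. Put
\[
\mu(h)=\nu(h^{1/2}),\qquad(\partial\mu)_{X,Y}=(\mu_X\otimes\mu_Y)\,\mu_{X\otimes Y}^{-1}.
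\]
The pairs $(1,\partial\mu(h))$ are central in $\tG$. We have $\partial\mu(h)^\sigma=\partial\mu(h)^{-1}=\partial\mu(\sigma h)$, and $\partial\mu$ acts on $\coev_X$ as $\nu_X\otimes\id$. So $\rho\cdot(\partial\mu)^{-1}$ is self-dual.

\subsection{Uniqueness and functoriality}

Let $\rho$ be self-dual. Consider the list $\uX=(X,Y,Y^*,X^*)$, the words $S=(1(23))4$ and $T=(12)(34)$, and the associativity path $\beta:S\to T$. Let
\[
v=((\id\otimes\coev_Y)\otimes\id)\circ\coev_X\in\Hom(\one,S(\uX)).
\]
The first condition of Definition \ref{defselfdual} and naturality give $\rho_S(h)v=v$. Moreover $\beta_{\uX}v=\coev_{X\otimes Y}$. By \eqref{deftG},
\[
(h\cdot\beta)_{\uX}\,v=\bigl(\rho_{X,Y}(h)\otimes\rho_{Y^*,X^*}(h)\bigr)\circ\coev_{X\otimes Y}.
\]
The second condition turns this into
\begin{equation}\label{formula}
(h\cdot\beta)_{\uX}\,v=\bigl(\rho_{X,Y}(h\,\sigma(h)^{-1})\otimes\id\bigr)\circ\coev_{X\otimes Y}.
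\end{equation}
The left side does not involve $\rho$. So \eqref{formula} determines the differential of $\rho_{X,Y}$ on $\mathfrak g^-$, and therefore $\rho_{X,Y}$ itself, by Lemma \ref{generate}. This proves uniqueness.

A linear braided functor $\Psi$ preserves duals and the morphisms $u_{\uX}$. So $\Psi(\rho_{X,Y})$ and $\rho_{\Psi X,\Psi Y}$ satisfy the same equation \eqref{formula}, and they coincide. This proves functoriality.

\subsection{Semisimple blocks}\label{subpure}

Suppose that all blocks are semisimple. Then the double braidings are semisimple, and hence so are all local monodromies. Each block underlies some CVHS of weight $0$ with integral bidegrees. Its limits at tangential base points are again pure of weight $0$, since the logarithms of the unipotent local monodromies vanish. So $(h\cdot u)_{\uX}$ depends only on the image of $h$ under the projection $r:G\to\bT$.

It follows that $h\mapsto(h,\rho(r(h)))$ is a homomorphism $G\to\tG$. Its restriction to $G'$ is self-dual, so it is $\rho$. We obtain compatible $G$-structures on the blocks in which $U$ and $\bT_w$ act trivially. These are CVHS of weight $0$.

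Finally take $h=t\in\bT$ in \eqref{formula}. Computed with the integral CVHS above, the left side is a Laurent polynomial in $t^2$. On the right side, $\rho_{X,Y}(t^2)$ acts in bidegree $(p,-p)$ by $t^{4p}$. Hence $p\in\frac12\Z$ for $n=2$, and the formula for $\rho_T$ gives the same for all $n$. This completes the proof of Theorem \ref{main}. \qed

\section{Hodge structures on non-semisimple modular functors}\label{sectionmodular}

\subsection{Lyubashenko's modular functor}

Let $\Cat$ be a modular category. From now on $\theta$ denotes its ribbon twist, and $L=\int^YY^*\otimes Y$ its coend. Projective objects of $\Cat$ form a tensor ideal and coincide with injective objects \cite{EGNO}. The twist and the double braiding are quasi-unipotent \cite{Et}, so Theorem \ref{main} applies.

For $(g,n)\neq(0,0),(0,1),(1,0)$, let $\cM_g^n$ be the moduli space of smooth curves of genus $g$ with $n$ marked points, non-zero tangent vectors at these points, and a non-zero vector in the anomaly line. The anomaly line is a fixed power of the determinant of the Hodge bundle. Gluing curves defines tangential maps between these spaces. Their fundamental groupoids, with these maps, are equivalent to the groupoids of extended surfaces with their gluings \cite[Chapter 6]{BK}. We use both descriptions.

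We need the following properties of the modular functor of $\Cat$; see \cite{Ly1,Ly2,FS}.
\begin{description}
\item[(M1)] There are local systems $\cV_g(\uX)$ on $\cM_g^n$ with fibers $\Hom(\one,X_1\otimes\dots\otimes X_n\otimes L^{\otimes g})$. They are left exact functors of each label, and come with permutation and vacuum isomorphisms. The loop in the anomaly line acts by a fixed scalar.
\item[(M2)] There are flat gluing maps from $\cV_{g_1}(\uX,Z^*)\boxtimes\cV_{g_2}(Z,\uX')$ and from $\cV_{g-1}(\uX,Z^*,Z)$ to the pullbacks of $\cV_{g_1+g_2}(\uX,\uX')$ and $\cV_g(\uX)$. They are dinatural in $Z$ and symmetric in the two sides. They commute with each other and with the maps of (M1).
\item[(M3)] In genus $0$, framed braids act through $c$ and $\theta$, and gluing is contraction with $\ev_Z$.
\item[(M4)] If one of the labels is projective, the gluing maps identify their target with the coend over $Z$ of their sources.
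\end{description}
We call the maps in (M1) and (M2), including those induced by morphisms of labels, \emph{structure maps}.

\begin{theorem}\label{mainmodular}
There is a unique family of periodic variations on the $\cV_g(\uX)$ for which all structure maps are morphisms, and for which $\cV_0(\uX)$ pulls back to the self-dual structure on $\cV(\one;\uX)$. In particular, all composition factors of the $\cV_g(\uX)$ support CVHS. If all the $\cV_g(\uX)$ are semisimple, the family comes from compatible CVHS of weight $0$ with bidegrees in $\frac12\Z$.
\end{theorem}

\subsection{Genus zero}

\begin{lemma}\label{genuszero}
The self-dual structure $\rho$ induces $G'$-structures on the $\cV_0(\uX)$, for which the structure maps of genus $0$ are equivariant.
\end{lemma}

\begin{proof}
The natural map $\Conf_n\times\Gm^{n+1}\to\cM_0^n$ is onto on fundamental groups. The pullback of a composition factor of $\cV_0(\uX)$ is the product of a CVHS and a unitary character. So the factor is fixed by $U(1)$, and $\cV_0(\uX)\in\cL$. Let $G'$ act by $\rho_T$ on the fiber over $(T,1)$. This is compatible with loops in $\Conf_n$. Loops in the torus are fixed by $G'$, by Lemma \ref{torus}. They act by scalars and by the $\theta_{X_i}$, which commute with $\rho_T$. So we have a $G'$-structure, and the maps of (M1) are equivariant.

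It is enough to check gluing at one base point. Take a word $S$ for $(\uX,Z^*)$ and a word $T$ for $\uX'$. Let $T^+$ be the word for $(Z,\uX')$ obtained by placing a letter to the left of $T$. Gluing $S$ to $T^+$ gives the word $S\circ T$, up to multiplying tangent vectors, including those at the node, by signs and by monomials in the small parameters. By Lemma \ref{torus}, transport between base points that differ in this way is $G'$-equivariant.

Write an element of $\Hom(\one,Z\otimes T(\uX'))$ as $b=(\id\otimes b')\coev_Z$. By (M3), gluing sends $a\otimes b$ to $(\id\otimes b')a$. Self-duality gives $\rho_{T^+}b=(\id\otimes\rho_Tb')\coev_Z$. Naturality gives $\rho_{S\circ T}(\id\otimes b')a=(\id\otimes\rho_Tb')\rho_Sa$. So gluing is equivariant.
\end{proof}

\subsection{Higher genus and point pushing}

The next lemma replaces the expression of Dehn twists by curve operators in \cite{AU}.

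\begin{lemma}\label{encircle}
Let $Q$ be projective. There are an object $Y$ and a morphism $f:Q\to Q\otimes Y^*\otimes Y$ such that, with $e=\id_Q\otimes\ev_Y$, for every $Z$,
\[
(e\otimes\id_Z)\circ(\id_{Q\otimes Y^*}\otimes c_{Z,Y}c_{Y,Z})\circ(f\otimes\id_Z)=\id_Q\otimes\theta_Z .
\]
\end{lemma}

\begin{proof}
The maps $(\ev_Y\otimes\id)(\id\otimes c_{Z,Y}c_{Y,Z})$ induce $\kappa_Z:L\otimes Z\to Z$. By non-degeneracy, every natural endomorphism of the identity functor has the form $\kappa_Z\circ(\vartheta\otimes\id)$ for some $\vartheta:\one\to L$; see \cite{Sh}. Choose $\vartheta$ corresponding to $\theta$. If $Y$ is a projective generator, then $Y^*\otimes Y\to L$ is an epimorphism. Take for $f$ a lift of $\id_Q\otimes\vartheta$.
\end{proof}

Let $\cV'$ be a twist of the system $\cV$, by $\gamma$ or by $h\in G(R)$, whenever it is defined. It has the same fibers and the same structure maps as $\cV\otimes R$, with $R=\C$ in the first case. So it satisfies (M1), (M2) and (M4), with the same anomaly scalar.

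\begin{proposition}\label{extension}
Let $J:\cV_0\otimes R\to\cV'_0$ be a family of flat isomorphisms that commutes with the structure maps of genus $0$. Then it extends uniquely to a family of flat isomorphisms in all genera that commutes with all structure maps.
\end{proposition}

\begin{proof}
We work with labelled surfaces and omit $\otimes R$. The anomaly scalars agree, so whether a map intertwines a mapping class does not depend on the lift of that class to the central extension. We therefore omit the extension from the notation.

Let $\Sigma$ be connected of genus $g$, with a projective label $Q$. A \emph{cut system} $\Gamma$ is a set of $g$ disjoint curves with connected complement. By (M4), $J$ induces an isomorphism $J_\Gamma:\cV(\Sigma)\to\cV'(\Sigma)$. It is natural in $(\Sigma,\Gamma)$ and in the labels. It commutes with vacuum maps, and with gluing a surface of genus $0$ to a boundary component. We show that it does not depend on $\Gamma$.

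\emph{Step 1: point pushing.} Let $b$ be a boundary component other than the one labelled $Q$. Suppose that $\Gamma'$ is obtained from $\Gamma$ by sliding one curve across $b$. Cutting along $\Gamma\cup\Gamma'$ gives a pair of pants and a connected surface of genus $0$ with a projective label. By (M4), elements glued from these two pieces span $\cV(\Sigma)$. Both $J_\Gamma$ and $J_{\Gamma'}$ act on them as $J\otimes J$, so $J_\Gamma=J_{\Gamma'}$.

Pushing $b$ along a loop changes $\Gamma$ by a sequence of such slides. By naturality, $J_\Gamma$ intertwines every such push.

\emph{Step 2: Dehn twists.} Take $Y,e,f$ from Lemma \ref{encircle}. Glue a pair of pants to the component labelled $Q$, and label the two new components $Q\otimes Y^*$ and $Y$. Call the result $\Sigma^+$. Gluing with the canonical element $a$ of the block of the pants gives a map
\[
\iota:\cV(\Sigma;Q\otimes Y^*\otimes Y,\dots)\longrightarrow\cV(\Sigma^+;Q\otimes Y^*,Y,\dots).
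\]
It is bijective by (M3) and (M4). Define $\iota'$ for $\cV'$ by gluing with $J(a)$. Every $J_\Gamma$ intertwines $\iota$ and $\iota'$, so $\iota'$ is bijective too.

Let $\alpha$ be a nonseparating curve, $D_\alpha$ its Dehn twist, and $\Gamma_0$ a cut system containing $\alpha$. In $\Sigma^+$ cut along $\Gamma_0$, let $\varphi$ push the component labelled $Y$ once around one copy of $\alpha$, so that it acts by the double braiding. Put
\[
\Phi=\cV(e)\,\iota^{-1}\,\cV(\varphi)\,\iota\,\cV(f),
\]
and define $\Phi'$ in the same way from $\cV'$. By Step 1, every $J_\Gamma$ intertwines $\Phi$ and $\Phi'$.

Lemma \ref{encircle}, (M3) and (M4) for $\Gamma_0$ give $\Phi=\cV(D_\alpha)$. The map $J_{\Gamma_0}$ intertwines $D_\alpha$, so also $\Phi'=\cV'(D_\alpha)$. Hence every $J_\Gamma$ intertwines $D_\alpha$. Nonseparating twists and boundary twists generate the pure mapping class group, which is transitive on cut systems. So $J_\Gamma$ is independent of $\Gamma$.

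\emph{Step 3: arbitrary labels.} Any label $X$ is the kernel of a map $Q^0\to Q^1$ between projective objects. By left exactness, $J$ restricts to an isomorphism for the label $X$. This restriction is natural and independent of the choices, since projective objects are injective. Closed surfaces are handled by the vacuum maps.

To check compatibility with gluing, we add to each piece a component labelled $\one$, and embed $\one$ in a projective object. We may thus assume that each piece has a projective label away from the gluing. Compatibility then follows from the definition of $J_\Gamma$. In the nonseparating case we take a cut system that contains the gluing curve. In the separating case we take the union of cut systems of the two pieces. Uniqueness follows from (M4) and left exactness.
\end{proof}

\subsection{Proof of Theorem \ref{mainmodular}}

We first show that $\cV_g(\uX)\in\cL^t$. The anomaly scalar is a root of unity, as one sees by taking determinants: for $g\geq3$, the group $\pi_1(\cM_g^0)$ has finite abelianization and $\cV_g\neq0$. Up to powers of this scalar, a Dehn twist acts on a subquotient of a sum of blocks on which it acts as some $\theta_Z$, by (M4) and left exactness. So Dehn twists are quasi-unipotent. The local monodromies at infinity are products of commuting Dehn twists and of the anomaly loop, which proves the claim.

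Next we show that $\cV_g(\uX)\in\cL$. Choose $\lambda$ of infinite order and $\gamma:\omega_1\to\omega_\lambda$. On mixed Hodge structures with integral bidegrees, both realizations equal $\omega$, so $\gamma$ is a tensor automorphism of $\omega$. The Tate object has non-zero twistor weight. After composing $\gamma$ with a tensor automorphism of $\omega_1$, we may therefore assume that it is trivial on $\C(1)$. Then $\gamma^{-1}$ acts on these structures as some $h\in G'(\C)$, and $E^\gamma=E^h$ for all $E\in\cL$.

By Lemma \ref{genuszero}, the action of $h$ is an isomorphism $\cV_0\to\cV_0^h=\cV_0^\gamma$ that commutes with the structure maps. Proposition \ref{extension} gives $\cV_g(\uX)\simeq\cV_g(\uX)^\gamma$. So $\lambda$ permutes the composition factors of $\cV_g(\uX)$, and they support CVHS by Lemma \ref{circle}.

The twist $\cV^h$ is now defined in all genera, for every $h\in G'(R)$. By Proposition \ref{extension}, the action of $h$ in genus $0$ extends to an isomorphism $J(h):\cV\otimes R\to\cV^h$. On fibers, $J(h)$ consists of linear automorphisms that satisfy $h\cdot u=J(h)_y\,u\,J(h)_x^{-1}$. By the uniqueness in Proposition \ref{extension}, they are multiplicative in $h$ and natural in $R$. So they form $G'$-structures for which the structure maps are equivariant, and no other $G'$-structures extend those of genus $0$. Proposition \ref{dictionary} gives the periodic variations.

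If all blocks are semisimple, then $\theta$ is semisimple, and hence so are all local monodromies. As in Section \ref{subpure}, composing the action of $\bT$ with $r:G\to\bT$ gives compatible CVHS of weight $0$. By uniqueness, they induce the periodic variations just constructed. Their bidegrees lie in $\frac12\Z$ by gluing. \qed

\end{document}
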